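\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\f}{\mathsf{f}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{maintheorem}{Theorem}
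\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\begin{document}
\title[Asymptotics of random tilings of arbitrary domains]{Asymptotics of Random Tilings of Arbitrary Domains via a Ward Identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the dimer model on a doubly periodic planar bipartite graph with periodic edge weights, in a large domain of arbitrary shape. We prove that wherever the limit shape has a tangent plane with slope in the interior of the Newton polygon, the local statistics converge to the ergodic Gibbs measure of that slope. This settles the local statistics conjecture of Cohn, Kenyon and Propp for domino tilings, and its extension to all periodic graphs in both the liquid and the gaseous phase. For general domains, the only case known before was that of uniformly random lozenge tilings.

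We also prove that the inverse Kasteleyn matrix converges. For lozenge tilings the limit is the incomplete beta kernel, which extends Petrov's bulk asymptotics of the correlation kernel from sawtooth polygons to all domains.
\end{abstract}

\maketitle

\section{Introduction}

A lozenge tiling of a domain can be viewed as a perfect matching (dimer covering) of a piece of the honeycomb graph, or as a stepped surface. The last two descriptions make sense for every doubly periodic planar bipartite graph with periodic edge weights. The square lattice, for example, gives domino tilings. This paper is about what a random covering of a large domain looks like in a window of fixed size. We first recall what is known and say what is added here. The precise statements are in \S\ref{sec:model}.

\subsection{Limit shapes}

As the domain grows, the rescaled random surface concentrates near a deterministic limit shape, which minimizes a surface tension functional \cite{CKP}, \cite{KOS}, \cite{Kuchumov}. The slopes of the limit shape lie in a convex polygon, the Newton polygon of the graph. Each slope $s$ in the interior of this polygon corresponds to exactly one ergodic translation invariant Gibbs measure $\mu_s$ \cite{Sheffield}. The measure $\mu_s$ is either liquid, with polynomially decaying correlations, or gaseous, with exponentially decaying ones \cite{KOS}.

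\subsection{Asymptotics in the bulk}

Cohn, Kenyon and Propp \cite[Conjecture 13.5]{CKP} predicted for domino tilings that near a point where the limit shape has slope $s$ one sees the measure $\mu_s$. The same is expected for every periodic graph; see \cite{BBG} for a recent account.

For uniformly random lozenge tilings this was proved for the hexagon in \cite{BKMM}, \cite{Gorin08}, and for certain domains without frozen regions in \cite{Kenyon08}, \cite{Laslier}. Petrov \cite[Theorem 2]{Petrov} proved it for sawtooth polygons with any number of sides, Gorin \cite{Gorin17} near straight boundaries, and finally Aggarwal \cite{Aggarwal} for general simply connected domains. Aggarwal couples the tiling with noncolliding Bernoulli walks, whose analysis goes back to Petrov's double contour integral. For other graphs and weights the conjecture has been known only for special families of domains, such as Aztec diamonds \cite{CJY}, \cite{BB} and astroidal zig-zag graphs \cite{BBG}.

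We prove the conjecture for all periodic graphs and weights, all domains, and all slopes in the interior of the Newton polygon (Theorem \ref{thm:bulk} and Corollary \ref{cor:CKP}). For slopes on the boundary of the polygon the statement is false (Remark \ref{rmk:sharp}).

\subsection{Asymptotics of the correlation kernel}

For his polygons, Petrov obtains more than convergence of measures: the inverse Kasteleyn matrix itself tends to the incomplete beta kernel of \cite{OR}. Huang \cite{Huang} has recently found the asymptotics of this matrix for a much larger class of simply connected polygons. The method of \cite{Aggarwal} bypasses the matrix. We show that it converges in every domain, and that the limit depends only on the slope (Theorem \ref{thm:kernel}). To our knowledge this is new even for uniformly random lozenge tilings.

\subsection{Technique}

We use no exact formula for a finite domain. The proof has three steps.

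First, a surface which is flat on a large scale is shown to be flat on all smaller scales. For uniform lozenge tilings such a local law is due to Aggarwal \cite{Aggarwal}, building on the comparison method of \cite{LT}. Our route is different. The mean height satisfies a comparison principle for the Euler--Lagrange equation, and we apply to it the doubling of variables of Ishii and Lions \cite{IL}, in the form of a reflection coupling (cf.\ \cite{LP}). As in \cite{IS}, the equation is needed only away from one value of the gradient. This is why the singularity of the surface tension at a gaseous slope does no harm.

Second, we deduce that the near-diagonal entries of the inverse Kasteleyn matrix, and their $2\times2$ minors, are approximately moments of almost local random variables.

Third, we use that the Kasteleyn operator commutes with lattice translations. Regarded as the generator of a continuous linear symmetry of this operator, a translation gives a Ward identity. The second step lets us apply the Cauchy--Schwarz inequality to this identity, as Mermin and Wagner did for continuous symmetries in two dimensions \cite{MW}, \cite{Mermin}. It follows that every local limit is translation invariant, and Sheffield's theorem identifies it. Ward identities for the gauge symmetry of dimers are used in \cite{GMT}. A Mermin--Wagner theorem for dimers of a different kind, based on a spin representation, is proved in \cite{TW}.

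\section{Model and results}\label{sec:model}

\subsection{Periodic graphs and height functions}

Let $\Gamma$ be a connected simple bipartite graph embedded in $\R^2$ with bounded faces. We assume that translations by $\Z^2$ preserve $\Gamma$, the colors (black and white) of its vertices, and its edge weights $\wt(e)>0$, and that $\Gamma/\Z^2$ is finite. We also assume that $\Gamma$ has a $\Z^2$-periodic perfect matching $M_*$.

The \emph{height function} $h$ of a perfect matching $M$ is the integer function on faces defined up to an additive constant by
\begin{equation}\label{height}
h(\f')-h(\f)=1_{e\in M}-1_{e\in M_*}.
\end{equation}
Here one passes from $\f$ to $\f'$ across the edge $e$, with its black end on the left. We fix a face $\f_0$, put $h(x):=h(\f_0+x)$ for $x\in\Z^2$, and extend $h$ piecewise linearly to $\R^2$. These functions are Lipschitz with a constant depending only on $\Gamma$.

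A $\Z^2$-periodic matching has $h(x)=h(0)+p\cdot x$ for some $p\in\Z^2$. The convex hull of these slopes $p$ is the \emph{Newton polygon} $\N$. We assume that its interior $\N^\circ$ is not empty.

A probability measure on perfect matchings of $\Gamma$ is \emph{Gibbs} if, given the matching off a finite set of edges, the rest is distributed proportionally to the product of its edge weights. A $\Z^2$-invariant measure has \emph{slope} $s$ if $\E(h(x)-h(0))=s\cdot x$.

\begin{theorem}[{\cite[Chapters 8--9]{Sheffield}; see also \cite[Theorem 2.1]{KOS}}]\label{thm:Sheffield}
For each $s\in\N^\circ$ there is a unique $\Z^2$-invariant ergodic Gibbs measure $\mu_s$ of slope $s$.
\end{theorem}

\subsection{Finite graphs and the correlation kernel}

Throughout, $G$ is a finite bipartite plane graph with positive edge weights and at least one perfect matching. A matching $M$ has weight $\wt(M):=\prod_{e\in M}\wt(e)$. We let $Z(G)$ be the total weight of the perfect matchings, and $\Pp_G(M):=\wt(M)/Z(G)$.

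We say that $G$ \emph{coincides with $\Gamma$} on a convex set $U$ if every face of $\Gamma$ within distance $C_\Gamma$ of $U$ is a face of $G$, with the same colors and weights. The constant $C_\Gamma$ is fixed so large that \eqref{height} defines $h$ on $U$ and on the nearby faces. We then write $H:=\E h$ for the mean height under $\Pp_G$. Nothing is assumed about $G$ away from $U$; in particular, the domain may have holes.

Let $D_r(x)$ be the closed disc of radius $r$ centered at $x$, and $D_r:=D_r(0)$. We write $\osc:=\max-\min$.

\begin{definition}
A function $g$ is \emph{$(s,\delta)$-flat} on $D_r(x)$ if
\[
\osc_{y\in D_r(x)}\big(g(y)-s\cdot y\big)\le\delta r .
\]
The graph $G$ is $(s,\delta)$-flat on a disc if it coincides with $\Gamma$ there and $H$ is $(s,\delta)$-flat.
\end{definition}

A \emph{Kasteleyn matrix} $K_G(w,b)=\pm\wt(wb)$ has rows indexed by white vertices and columns by black ones. The product of the signs along a cycle of length $2k$ enclosing $n$ vertices is $(-1)^{k+n+1}$. All terms of $\det K_G$ then have the same sign, and $|\det K_G|=Z(G)$. We fix a periodic Kasteleyn matrix $K_\Gamma$ of $\Gamma$ \cite[\S3.1]{KOS}. On a disc where $G$ coincides with $\Gamma$, the two matrices differ by signs attached to vertices, and we always normalize $K_G$ so that they agree there. The matrix $A_G:=K_G^{-1}$ is a correlation kernel \cite{Kenyon97}: for distinct edges,
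\begin{equation}\label{det}
\Pp_G(w_1b_1,\dots,w_kb_k\in M)=\det[A_G(b_i,w_j)]_{i,j=1}^k\prod_{i=1}^kK_G(w_i,b_i).
\end{equation}

\subsection{Asymptotics in the bulk}

\begin{maintheorem}[Asymptotics in the bulk]\label{thm:bulk}
Let $s\in\N^\circ$. Suppose that $G_n$ is $(s,\delta_n)$-flat on $D_{R_n}$, where $R_n\to\infty$ and $\delta_n\to0$. Then for all edges $e_1,\dots,e_k$ of $\Gamma$,
\[
\Pp_{G_n}(e_1,\dots,e_k\in M)\to\mu_s(e_1,\dots,e_k\in M).
\]
\end{maintheorem}

\begin{corollary}[The local statistics conjecture]\label{cor:CKP}
Let $U$ be a disc centered at $x_0$, and let $G_n$ coincide with $\Gamma$ on $nU$. Suppose that $n^{-1}(h(nx)-h(nx_0))$ converges in probability, uniformly on $U$, to a deterministic limit shape $\mathfrak h$. Suppose that $\mathfrak h$ is differentiable at $x_0$ and $s:=\nabla\mathfrak h(x_0)\in\N^\circ$. Then for any $x_n\in\Z^2$ with $x_n/n\to x_0$, the random matching of $G_n$ translated by $-x_n$ converges locally to $\mu_s$.
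\end{corollary}

\begin{proof}
The rescaled mean heights converge uniformly to $\mathfrak h$. So if $R_n/n\to0$ slowly enough, the graphs $G_n-x_n$ satisfy the assumptions of Theorem \ref{thm:bulk}.
\end{proof}

For the square lattice with unit weights this is the conjecture of \cite{CKP}. For the honeycomb with unit weights it recovers the theorem of \cite{Aggarwal}, and with it \cite[Theorem 2]{Petrov} in the liquid region.

\begin{remark}\label{rmk:sharp}
Theorem \ref{thm:bulk} fails for $s\in\partial\N$, already for lozenges. Stack horizontal rows of equal length, each made of one of the two lozenges that have horizontal sides. The resulting domain has only one tiling. The proportion of rows of each kind can be tuned to give any slope on a side of the triangle $\N$, while the row through the origin changes with the parity of $n$.
\end{remark}

\subsection{Asymptotics of the kernel}

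For lozenge tilings we use the coordinates of \cite[\S6]{Petrov}. The white vertex $(x,n)$ is adjacent to the black vertices $(x,n)$, $(x,n-1)$ and $(x+1,n-1)$, and $K_\Gamma=1$ on all edges. The slopes $s\in\N^\circ$ correspond homeomorphically to the points $\Omega$ of the upper half plane. The $\mu_s$-probabilities of the three edges above are the angles of the triangle $0,\Omega,1$, divided by $\pi$. The \emph{incomplete beta kernel} \cite{OR} is
\[
\mathrm B_\Omega(m,l):=\frac1{2\pi\mathrm i}\int_{\bar\Omega}^{\Omega}(1-u)^mu^{-l-1}\,du,
\]
with the path meeting the real line in $(0,1)$ if $m\ge0$ and in $(-\infty,0)$ if $m<0$.

\begin{maintheorem}[Correlation kernel]\label{thm:kernel}
Let $s\in\N^\circ$.
\begin{enumerate}[\rm(i)]
\item There is $\delta>0$, and for each $\rho$ a constant $C$, with the following property. If $G$ is $(s,\delta)$-flat on $D_R$ and $R\ge C$, then for $b,w\in D_\rho$ and $a\in\Z^2\cap D_\rho$,
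\[
|A_G(b,w)|\le C,\qquad |A_G(b+a,w+a)-A_G(b,w)|\le\frac{C}{\sqrt{\log R}}.
\]
\item Under the assumptions of Theorem \ref{thm:bulk}, $A_{G_n}(b,w)\to A_s(b,w)$ for all $b,w$, where $A_s$ depends only on $K_\Gamma$ and $s$.
\item For uniformly random lozenge tilings, with $b=(y,m)$ and $w=(x,n)$,
\begin{equation}\label{beta}
A_s(b,w)=(-1)^{y-x+m-n}\,\mathrm B_\Omega(m-n,x-y).
\end{equation}
\end{enumerate}
\end{maintheorem}

The rate in (i) is presumably far from optimal. We obtain no rate in (ii) or in Theorem \ref{thm:bulk}, because the limit is identified by compactness.

\subsection{Gibbs measures with an asymptotic slope}

Theorem \ref{thm:bulk} also removes the assumption of translation invariance from Theorem \ref{thm:Sheffield}.

\begin{maintheorem}[Uniqueness]\label{thm:Liouville}
Let $s\in\N^\circ$, and let $\mu$ be a Gibbs measure under which $R^{-1}\osc_{x\in D_R}(h(x)-s\cdot x)\to0$ in probability as $R\to\infty$. Then $\mu=\mu_s$.
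\end{maintheorem}

The first step of the proof occupies \S\S\ref{sec:comb}--\ref{sec:flat}, the second \S\ref{sec:obs}, and the third \S\ref{sec:Ward}.

\section{Combinatorics of height functions}\label{sec:comb}

Positive constants $C,c$ may change from line to line. They depend on $\Gamma$ and on the parameters fixed in the statement at hand, but never on $G$ or on the scales $R,r,t,\ell$. We place each face at one of its points, chosen periodically. The height of the face differs by $O(1)$ from the value of $h$ at that point.

The \emph{boundary state} $\xi$ of a matching $M$ on a bounded set $\Lambda$ is the set of edges of $M$ with exactly one end in $\Lambda$. We write $\Gamma_\xi$ for the subgraph of $\Gamma$ induced by the vertices in $\Lambda$ which are not covered by $\xi$.

\subsection{Discretization, gluing and monotonicity}

The facts in this subsection are standard; cf.\ \cite{CKP}, \cite{Sheffield}. An integer function $h$ on faces is a height function if and only if, in the notation of \eqref{height},
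\begin{equation}\label{constraint}
h(\f')-h(\f)+1_{e\in M_*}\ge0\qquad\text{for every edge }e.
\end{equation}
Indeed, the left-hand sides always sum to $1$ around a vertex. Real solutions of \eqref{constraint} are preserved by maxima, minima, adding constants, and taking the integer part.

\begin{lemma}\label{lem:discretize}
Let $U$ be a convex set with nonempty interior, and let $\psi$ be Lipschitz on $U$ with $\nabla\psi\in\N$ almost everywhere. Then there is a height function $\hat\psi$ on $\Gamma$ with $|\hat\psi-\psi|\le C$ on $U$, where $C$ depends only on $\Gamma$.
\end{lemma}

\begin{proof}
For each vertex $p$ of $\N$ take a periodic matching with height function $h_p(x)=p\cdot x$. Put
\[
\hat\psi(\f):=\Big\lfloor\inf_{y\in U}\max_p\big(\psi(y)-p\cdot y+h_p(\f)\big)\Big\rfloor .
\]
This is a height function within $O(1)$ of $\inf_{y\in U}(\psi(y)+\max_pp\cdot(x-y))$. The latter function is finite everywhere and equals $\psi(x)$ on $U$.
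\end{proof}

\begin{lemma}\label{lem:glue}
Let $\la$ be an affine function whose slope lies in $\N$ at distance at least $\kappa>0$ from $\partial\N$. Let $\tau\colon\R^2\to\R$ be $1$-Lipschitz, and let $m\ge1$. Let $h_1,h_2$ be integer functions on some set of faces, both within $m$ of $\la$. Then there is an integer function $h$ on this set with
\[
|h-\la|\le Cm,\qquad h=h_1\text{ on }\{\tau\le-Cm\},\qquad h=h_2\text{ on }\{\tau\ge Cm\},
\]
which satisfies \eqref{constraint} at each edge where both $h_1$ and $h_2$ do. Here $C$ depends only on $\Gamma$ and $\kappa$.
\end{lemma}

\begin{proof}
Let $g_\pm$ be the height functions given by Lemma \ref{lem:discretize} for $\la\pm\kappa\tau$. Then $h:=\max(\min(h_1,g_-),\min(h_2,g_+))$ has the stated properties.
\end{proof}

For a finite set $S$ of faces and a height function $g$, let $\Pp^{S,g}$ be the measure on the height functions equal to $g$ off $S$. The weight $\wt(h)$ of such a function is the product of the weights of the matched edges that border $S$.

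\begin{lemma}\label{lem:monotone}
Let $g\le g'$ on the faces outside $S$ that are adjacent to $S$, and let $m\ge0$. Then on $S$ the measure $\Pp^{S,g}$ is stochastically dominated by $\Pp^{S,g'}(\,\cdot\mid h\ge g'-m)$. Likewise, $\Pp^{S,g}(\,\cdot\mid h\le g+m)$ is dominated by $\Pp^{S,g'}$.
\end{lemma}

\begin{proof}
By \eqref{height}, $\log\wt(h)$ is an affine function of $h$. So in either case the first measure $P_1$ and the second measure $P_2$ satisfy
\[
P_1(h)P_2(h')\le P_1(\min(h,h'))\,P_2(\max(h,h')).
\]
The four functions theorem \cite{AD} gives $P_1(E)\le P_2(E)$ for increasing events $E$.
\end{proof}

\subsection{Superposition of two matchings}

The next two lemmas use the familiar operation of exchanging two matchings along the cycles of their union. An estimate like the first one appears in \cite{CEP}.

\begin{lemma}\label{lem:conc}
Let $G$ coincide with $\Gamma$ on a convex set containing $x$ and $y$, and let $T:=h(x)-h(y)$. Then
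\[
\Pp_G(|T-\E T|\ge u)\le2\exp\big(-cu^2/(1+|x-y|)\big),\qquad u\ge0.
\]
\end{lemma}

\begin{proof}
Up to a bounded term, $T$ is the height change along a dual path crossing $n\le C(1+|x-y|)$ edges, so we may assume that it is this height change. Let $M,M'$ be independent samples. Their union consists of double edges and disjoint cycles. Given the union, each cycle is divided between $M$ and $M'$ in one of two equally likely ways, independently of the others.

A cycle contributes $\pm1$ to $T(M)-T(M')$ if it separates the ends of the path, and $0$ otherwise. At most $n$ cycles separate them. By Jensen's inequality,
\[
\E e^{\vartheta(T-\E T)}\le\E e^{\vartheta(T(M)-T(M'))}\le e^{n\vartheta^2/2},\qquad\vartheta\in\R,
\]
and the claim follows.
\end{proof}

A \emph{dipole} is a pair $\dd=(b,w)$ of a black and a white vertex, not necessarily adjacent. Its \emph{size} is $|b-w|$. For each dipole fix a shortest path from $w$ to $b$ in $\Gamma$.

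Let $G^\circ$ be obtained from $G$ by deleting one dipole or two disjoint ones, whose paths lie in a disc where $G$ coincides with $\Gamma$. Given a perfect matching $M^\circ$ of $G^\circ$, add to $1_{e\in M^\circ}$ the values $+1,-1,\dots,+1$ along each of these paths. The resulting function on edges sums to $1$ at every vertex of $G$. Through \eqref{height} it therefore defines an integer function $h^\circ$ on the disc, which satisfies \eqref{constraint} off the paths.

\begin{lemma}\label{lem:dipole}
Suppose that the dipoles have size at most $\rho$ and that $Z(G^\circ)>0$. Then $\Pp_{G^\circ}$ and $\Pp_G$ can be coupled so that $\osc(h^\circ-h)\le C$, where $C$ depends only on $\Gamma$ and $\rho$.
\end{lemma}

\begin{proof}
Take independent samples $M^\circ$ and $M'$ of the two measures. Their union consists of double edges, cycles, and at most two paths ending at the deleted vertices. Exchanging the matchings along all the cycles is a weight preserving involution on pairs. So the matching $M$ which it makes out of $M'$ has law $\Pp_G$.

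Now $M$ and $M^\circ$ differ only along at most two disjoint paths. Hence $h^\circ-h$ extends to all faces of $G$. It changes only across these paths and the fixed paths of the dipoles, and by a bounded amount. All these paths together form a forest with $O(1)$ additional edges, which cuts the plane into $O(1)$ regions. This bounds the oscillation.
\end{proof}

\section{Comparison principle for the mean height}\label{sec:comparison}

\subsection{Formulation of the result}

We recall the surface tension from \cite[\S3]{KOS}. Fix dual paths from $\f_0$ to $\f_0+(1,0)$ and to $\f_0+(0,1)$. For an edge $e$, count the crossings of $e$ by all translates of each path, with the signs of \eqref{height}. Subtract from this vector the same vector for the edge of $M_*$ at the white end of $e$, and call the result $\nu(e)\in\Z^2$. For a finite set $M$ of edges put $\nu(M):=\sum_{e\in M}\nu(e)$.

An \emph{$\ell$-square} is a translate of $[0,\ell)^2$ by a vector of $\ell\Z^2$. If $M_\Lambda$ is the set of edges of a perfect matching with both ends in an $\ell$-square $\Lambda$, then
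\begin{equation}\label{flux}
\int_\Lambda\nabla h=\nu(M_\Lambda)+O(\ell).
\end{equation}
The vector $\nu(M_\Lambda)$ depends only on the boundary state, since the alternating sum of $\nu$ along any cycle of $\Gamma$ is zero.

For $z=(z_1,z_2)$ let $K_n(z)$ be the matrix of the torus graph $\Gamma/n\Z^2$ in which an edge $e$ contributes $K_\Gamma(e)z^{\nu(e)}$. The Fourier transform brings $K_n(z)$, by unitary changes of bases, to the direct sum of the matrices $K_1(\zeta_1z_1,\zeta_2z_2)$ with $\zeta_1^n=\zeta_2^n=1$. Let $P(z):=\det K_1(z)$, a nonzero Laurent polynomial. The \emph{Ronkin function} $F(B)$, $B\in\R^2$, is the mean of $\log|P|$ over the torus $\mathbb T_B:=\{|z_1|=e^{B_1},|z_2|=e^{B_2}\}$. It is convex and Lipschitz.

\begin{theorem}[{\cite[Theorem 3.6, Corollary 3.7]{KOS}, \cite[(4.10)]{KO}}]\label{thm:sigma}
The surface tension $\si(p):=\sup_B(B\cdot p-F(B))$ is smooth on $\N^\circ\setminus\Z^2$, where $\det D^2\si=\pi^2$. In particular, $D^2\si$ is positive definite there.
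\end{theorem}

For the rest of this section fix a compact set $Q\subset\N^\circ\setminus\Z^2$. By Legendre duality, for $p\in Q$, $B=\nabla\si(p)$ and $|B'-B|\le c$,
\begin{equation}\label{Legendre}
F(B)=B\cdot p-\si(p),\qquad F(B')\le B'\cdot p-\si(p)+C|B'-B|^2.
\end{equation}

\begin{proposition}\label{prop:comparison}
Put $\theta:=1/72$. Let $U$ be a filled ellipse of diameter at most $t$, where $t\ge1$, and let $G$ coincide with $\Gamma$ on $U$. Let $\psi\in C^2(U)$ satisfy
\[
\nabla\psi\in Q,\qquad|D^2\psi|\le1/t,\qquad\dv\big(\nabla\si(\nabla\psi)\big)\le0 .
\]
Then
\[
\max_U(H-\psi)\le\max_{\partial U}(H-\psi)+Ct^{1-\theta},
\]
where $C$ depends only on $\Gamma$ and $Q$. If the divergence is nonnegative instead, the same holds for $\psi-H$.
\end{proposition}

We note one consequence before turning to the proof.

\begin{corollary}\label{cor:boundary}
Let $s\in\N^\circ$ and $\delta>0$, and let $r$ be large depending on them. Let $M$ be a matching which covers all vertices in $D_{r+C}(x)$ and whose height function is $(s,\delta/4)$-flat on $D_r(x)$. Let $\xi$ be its boundary state on $D_r(x)$. Then $\Gamma_\xi$ is $(s,\delta)$-flat on $D_{r-C}(x)$. Here $C$ depends only on $\Gamma$.
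\end{corollary}

\begin{proof}
A perfect matching of $\Gamma_\xi$ differs from $M$ by cycles with vertices in $D_r(x)$. So on $\partial D_{r-C}(x)$ its height function agrees with that of $M$ up to a constant and $O(1)$. Apply both halves of Proposition \ref{prop:comparison} to $\psi(y)=p\cdot y$, where $p\in\N^\circ\setminus\Z^2$ and $|p-s|\le\delta/10$.
\end{proof}

\subsection{Partition functions of squares}

For the boundary state $\xi$ of a perfect matching of $\Gamma$ on an $\ell$-square, put $Z_B(\xi):=\sum_M\wt(M)e^{B\cdot\nu(M)}$. The sum is over the perfect matchings of $\Gamma_\xi$.

\begin{lemma}\label{lem:upper}
Uniformly in $\xi$, in $\ell\ge2$, and in $B$ from a bounded set,
\[
\log Z_B(\xi)\le\ell^2F(B)+C\ell\log\ell .
\]
\end{lemma}

\begin{proof}
Take $n=\ell+O(1)$ such that $\Gamma_\xi$ is an induced subgraph of $\Gamma/n\Z^2$. Two matchings of $\Gamma_\xi$ differ by cycles enclosing even numbers of vertices. So they have the same Kasteleyn sign, and they also have the same $\nu$. Therefore, for every $z\in\mathbb T_B$, the number $Z_B(\xi)$ is the modulus of a minor of $K_n(z)$, obtained by deleting $m\le C\ell$ rows and $m$ columns.

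Such a minor is bounded by the product of all but the $m$ smallest singular values. Thus for $0<\eta<1$,
\[
Z_B(\xi)\le\eta^{-m}\det\big(K_n(z)^*K_n(z)+\eta^2\big)^{1/2}.
\]
Factor the determinant by the Fourier transform, and use $\det(K_1^*K_1+\eta^2)\le|P|^2+C\eta^2$. Taking logarithms and averaging over $z\in\mathbb T_B$, we get for any fixed $\alpha\in(0,1)$
\[
\log Z_B(\xi)\le m\log(1/\eta)+n^2F(B)+Cn^2\eta^\alpha\operatorname{mean}_{\mathbb T_B}|P|^{-\alpha}.
\]

The last mean is bounded if $\alpha$ is small. To see this, substitute $z_2z_1^k$ for $z_2$ with $k$ large, so that the leading coefficient of $P$ in $z_1$ is a monomial. Then factor $P$ in $z_1$ and apply H\"older's inequality. It remains to take $\eta=\ell^{-1/\alpha}$.
\end{proof}

\begin{lemma}\label{lem:lower}
For $p\in Q$ and $\ell\ge C$ there is an $\ell\Z^2$-periodic perfect matching of $\Gamma$ whose slope $p'$ and boundary state $\xi$ on an $\ell$-square satisfy
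\[
|p'-p|\le C\ell^{-1/3},\qquad\log Z_0(\xi)\ge-\ell^2\si(p)-C\ell^{5/3}.
\]
\end{lemma}

\begin{proof}
Let $B=\nabla\si(p)$. The mean of $\log|\det K_\ell|$ over $\mathbb T_B$ is $\ell^2F(B)$. Hence the sum of $\wt(M)e^{B\cdot\nu(M)}$ over the matchings of $\Gamma/\ell\Z^2$ is at least $e^{\ell^2F(B)}$. There are at most $e^{C\ell}$ boundary states, so some periodic matching has $\log Z_B(\xi)\ge\ell^2F(B)-C\ell$.

Let $p'$ be its slope. By \eqref{flux} and \eqref{Legendre}, for bounded $B'$,
\begin{equation}\label{ZB}
\ell^{-2}\log Z_{B'}(\xi)\ge B\cdot p-\si(p)+(B'-B)\cdot p'-C/\ell .
\end{equation}
For $B'$ near $B$, Lemma \ref{lem:upper} and \eqref{Legendre} turn this into
\[
(B'-B)\cdot(p'-p)\le C|B'-B|^2+C\ell^{-1}\log\ell .
\]
Taking $B'-B$ of length $\ell^{-1/3}$ in the direction of $p'-p$ gives the first claim. The second follows from \eqref{ZB} with $B'=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:comparison}}

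We may assume that $t$ is large. Let $S$ be the set of faces placed in $U$, and let $\hat\psi$ be given by Lemma \ref{lem:discretize}. Put $m:=C't^{5/12}$, where $C'$ is a large constant. Let $\mathcal H$ be the set of height functions on $\Gamma$ with $h=\hat\psi$ off $S$ and $h\ge\hat\psi-m$. Let $H^+$ be the mean height on $\mathcal H$ with respect to the weights $\wt(h)$.

\smallskip
\textbf{1.} (reduction) Under $\Pp_G$, consider the faces outside $S$ that are adjacent to $S$. Normalize $h$ to vanish at one of them, and let $k$ be the maximum of $h-\hat\psi$ over them. Given their heights and the edges not bordering $S$, the heights on $S$ have law $\Pp^{S,h}$. So Lemma \ref{lem:monotone} gives $H\le H^++\E k$ on $S$. By Lemma \ref{lem:conc},
\[
\E k\le\max_{\partial U}(H-\psi)+C\sqrt{t\log t}.
\]
It is thus enough to show that $v:=H^+-\psi\le Ct^{1-\theta}$ on $U$.

\smallskip
\textbf{2.} (lower bound) We claim that
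\begin{equation}\label{lowerZ}
\log\sum_{h\in\mathcal H}\wt(h)\ge-\int_U\si(\nabla\psi)-Ct^{23/12}.
\end{equation}
Let $\ell:=\lfloor t^{1/4}\rfloor$ and $L:=\ell^2$. On an $L$-square contained in $U$, the function $\psi$ is within $O(1)$ of its tangent plane at the center, which has some slope $p\in Q$. Take the periodic matching of Lemma \ref{lem:lower} for this $p$, and refill its $\ell$-squares in any way that keeps their boundary states. Refilling changes the heights by $O(\ell)$. So, after a shift, the resulting height function is within $C(\ell+L\ell^{-1/3})\le Ct^{5/12}$ of the tangent plane on the $L$-square.

Use Lemma \ref{lem:glue} to glue this function to $\hat\psi$ in a layer of width $Ct^{5/12}$ along the inside of the boundary of the $L$-square. Doing so in all the $L$-squares contained in $U$ produces an element of $\mathcal H$, provided $C'$ is large. The $\ell$-squares away from the layers keep their fillings, which can be chosen independently. They cover $U$ except for an area $O(tL+t^2\cdot t^{5/12}/L)=O(t^{23/12})$. By Lemma \ref{lem:lower}, each such square $\Lambda$ contributes at least $-\int_\Lambda\si(\nabla\psi)-C\ell^{5/3}$ to the logarithm. This proves \eqref{lowerZ}.

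\smallskip
\textbf{3.} (upper bound) Let $\beta$ be a bounded vector field on $U$ with Lipschitz constant $O(1/t)$. Then
\begin{equation}\label{upperZ}
\log\sum_{h\in\mathcal H}\wt(h)\exp\Big(\int_U\beta\cdot\nabla h\Big)\le\int_UF(\beta)+Ct^{23/12}.
\end{equation}
Indeed, fix all the edges except those inside the $L$-squares contained in $U$. The number of choices, and their weights, are $\exp O(tL+t^2/L)$. Replace $\beta$ by a constant on each $L$-square, at a total cost $O(tL)$ in the exponent. Then apply \eqref{flux} and Lemma \ref{lem:upper} to each square. All the errors add up to $O(t^{3/2}\log t)$.

\smallskip
\textbf{4.} (conclusion) Fix $x_0\in U$ and set
\[
B(x):=\nabla\si(\nabla\psi(x)),\qquad\beta(x):=B(x)-\eta\,\frac{x-x_0}t,\qquad\eta:=t^{-1/24}.
\]
Subtract \eqref{lowerZ} from \eqref{upperZ}. Jensen's inequality and \eqref{Legendre} give
\[
\int_U\beta\cdot\nabla v\le C\eta^2t^2+Ct^{23/12}\le Ct^{23/12}.
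\]
Since $v=O(1)$ on $\partial U$, the left-hand side equals $\int_U(2\eta/t-\dv B)v+O(t)$. We have $0\le-\dv B\le C/t$ and $v\ge-m-C$. It follows that
\[
\int_U\max(v,0)\le C\frac t\eta\big(t^{23/12}+mt\big)\le Ct^{71/24}.
\]
The function $v$ is Lipschitz and is $O(1)$ on $\partial U$. So either $\max v\le C$, or the last integral is at least $c(\max v)^3$. Therefore $\max v\le Ct^{71/72}$, as required.

The second half of the proposition is proved in the same way, with the constraint $h\le\hat\psi+m$ and with $-\eta$ in place of $\eta$. \qed

\section{Flatness on all scales}\label{sec:flat}

\subsection{Formulation of the result}

In this section and the next, the center of the disc $D_R$ plays no role and can be any point.

\begin{proposition}\label{prop:flat}
For $s\in\N^\circ$ and $\eps>0$ there are $\delta=\delta(s,\eps)>0$ and $C,c$ such that the following holds whenever $G$ is $(s,\delta)$-flat on $D_R$. For all $x,y\in D_{R/2}$,
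\begin{equation}\label{Lipschitz}
|H(x)-H(y)-s\cdot(x-y)|\le\tfrac\eps4|x-y|+C.
\end{equation}
Moreover, for every disc $D_r(x)\subset D_{R/2}$,
\begin{equation}\label{locallaw}
\Pp_G\big(h\text{ is not $(s,\eps)$-flat on }D_r(x)\big)\le Ce^{-cr}.
\end{equation}
The bound \eqref{locallaw} also holds for $h^\circ$ under the measure $\Pp_{G^\circ}$ of Lemma \ref{lem:dipole}. In that case $C$ depends on $\rho$, but $\delta$ does not.
\end{proposition}

The bound \eqref{locallaw} follows from \eqref{Lipschitz} by Lemma \ref{lem:conc} and a union bound over $O(r^2)$ points. Its version for $h^\circ$ follows in the same way, using Lemma \ref{lem:dipole}. So we only need to prove \eqref{Lipschitz}.

\subsection{A mean value inequality}

For $p\in\N^\circ\setminus\Z^2$ let $a_p:=(D^2\si(p))^{1/2}$. This positive definite matrix depends smoothly on $p$. We denote the average over the unit circle by $\langle\cdot\rangle$.

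\begin{lemma}\label{lem:mean}
Let $Q\subset\N^\circ\setminus\Z^2$ be compact. Let $p\in Q$, $t\ge1$ and $0<\la\le c$. Suppose that $G$ coincides with $\Gamma$ on the ellipse $x+ta_pD_1$, and that
\[
H(x+ta_p\om)-H(x)-p\cdot ta_p\om\le g(\om)\qquad\text{for }|\om|=1,
\]
where $g$ has Lipschitz constant $\la t$. Then $\langle g\rangle\ge-C(\la^{9/8}t+t^{1-\theta})$. If the assumed inequality is reversed, then $\langle g\rangle\le C(\la^{9/8}t+t^{1-\theta})$.
\end{lemma}

\begin{proof}
Extend $g$ harmonically to $D_1$ and put $\tilde g(\om):=g((1-\la^{1/4})\om)$. The harmonic extension is $\frac12$-H\"older with constant $C\la t$, so $|\tilde g-g|\le C\la^{9/8}t$ on the circle. Interior estimates give $|\nabla\tilde g|\le C\la^{3/4}t$ and $|D^2\tilde g|\le C\la^{1/2}t$. Define
\[
\psi(x+ta_p\om):=H(x)+p\cdot ta_p\om+\tilde g(\om)+C'\la^{5/4}t\,(1-|\om|^2),\qquad\om\in D_1 .
\]
Then $\tr(D^2\si(p)D^2\psi)=-4C'\la^{5/4}/t$.

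If $\la$ is small depending on $C'$, we also have $|\nabla\psi-p|\le C\la^{3/4}$ and $|D^2\psi|\le C\la^{1/2}/t$, with $C$ independent of $C'$. Hence $\tr(D^2\si(\nabla\psi)D^2\psi)\le0$ when $C'$ is large. Apply Proposition \ref{prop:comparison} with a compact neighborhood of $Q$, and evaluate at $x$, using $\tilde g(0)=\langle g\rangle$. For the reversed inequality replace $C'$ by $-C'$.
\end{proof}

\subsection{Doubling of variables}

Fix $0<\kappa\le\eps/12$ such that $D_{4\kappa}(s)$ lies in $\N^\circ$ and contains no integer point except possibly $s$. We use Lemma \ref{lem:mean} with the annulus
\[
Q:=\{p:\kappa/2\le|p-s|\le4\kappa\}.
\]
Below, $\delta$ is small, and the constants depend on $\kappa$ but not on $\delta$.

Put $\gamma:=\theta/30$. Define $\varphi$ on $[0,2R]$ and $\chi$ on $\R^2$ by $\varphi(0)=0$ and
\[
\varphi'(d):=\kappa\Big(2+(1+d)^{-\gamma}-\frac d{2R}\Big),\qquad
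\chi(x):=\frac{64\delta}R\dist(x,D_{R/2})^2 .
\]
Then $\kappa\le\varphi'\le3\kappa$, and $\varphi''(d)\le-c(d^{-1-\gamma}+R^{-1})$ for $d\ge1$. Let $(x,y)$ maximize
\[
\Phi(x,y):=H(x)-H(y)-s\cdot(x-y)-\varphi(|x-y|)-\chi(x)
\]
over $D_R\times D_R$, and put $d:=|x-y|$. Inequality \eqref{Lipschitz} will follow if $\Phi(x,y)\le C$. Since $H$ is Lipschitz, $\Phi(x,y)\le Cd$. So we assume that $\Phi(x,y)>0$ and that $d$ is large, and derive a contradiction.

From $\Phi(x,y)>0$ we get $\kappa d\le\delta R$ and $\chi(x)\le\min(\delta R,Cd)$. Hence $|x|\le5R/8$ and $d\le R/8$. The vector $q:=\nabla\chi(x)$ satisfies $|q|^2=256\,\delta\chi(x)/R$, so
\begin{equation}\label{q}
|q|\le16\delta,\qquad|q|^2\le C\delta d/R .
\end{equation}
Let $e:=(x-y)/d$, $p':=s+\varphi'(d)e$ and $p:=p'+q$. Both $p$ and $p'$ lie in $Q$.

Set $t:=d^{1-\theta/3}$. For unit vectors $\om,\om'$ write $v:=ta_p\om$ and $v':=ta_{p'}\om'$, and define
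\begin{align*}
V(\om)&:=H(x+v)-H(x)-p\cdot v,\\
V'(\om')&:=H(y+v')-H(y)-p'\cdot v',\\
\mathcal E(\om,\om')&:=\varphi(|de+v-v'|)-\varphi(d)-\varphi'(d)\,e\cdot(v-v')+64\delta|v|^2/R .
\end{align*}
The points $x+v$ and $y+v'$ lie in $D_R$, and $\chi(x+v)\le\chi(x)+q\cdot v+64\delta|v|^2/R$. So the maximality of $\Phi(x,y)$ gives $V(\om)-V'(\om')\le\mathcal E(\om,\om')$.

The function $\mathcal E$ has Lipschitz constant $\la t$ with $\la=Ct/d$. The same is then true of
\[
g(\om):=\min_{\om'}\big(V'(\om')+\mathcal E(\om,\om')\big),\qquad
g'(\om'):=\max_{\om}\big(g(\om)-\mathcal E(\om,\om')\big).
\]
These functions satisfy $V\le g$, $V'\ge g'$ and $g(\om)-g'(\om')\le\mathcal E(\om,\om')$. Apply Lemma \ref{lem:mean} at $x$ and at $y$. For every orthogonal map $\Sigma$ we obtain
\begin{equation}\label{Elower}
\langle\mathcal E(\om,\Sigma\om)\rangle\ge\langle g\rangle-\langle g'\rangle\ge-C\big((t/d)^{9/8}t+t^{1-\theta}\big).
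\end{equation}

Choose the reflection $\Sigma\om:=\om-2(\om\cdot n)n$, where $n$ is the unit vector along $a_p^{-1}e$. For $\om'=\Sigma\om$,
\[
v-v'=\frac{2t\,(\om\cdot n)}{|a_p^{-1}e|}\,e+O(t|q|).
\]
So the component of $v-v'$ along $e$ has mean square at least $ct^2$, while the orthogonal component is $O(t|q|)$. At the point $de$, the Hessian of $\varphi(|\cdot|)$ has eigenvalues $\varphi''(d)$ and $\varphi'(d)/d$ in these two directions. The third derivatives near this point are $O(d^{-2})$. Taylor's formula yields
\[
\langle\mathcal E(\om,\Sigma\om)\rangle\le-ct^2\Big(d^{-1-\gamma}+\frac1R\Big)+Ct^2\Big(\frac{|q|^2}d+\frac\delta R+\frac t{d^2}\Big).
\]
By \eqref{q}, the term $-ct^2/R$ absorbs the first two error terms when $\delta$ is small. Comparing with \eqref{Elower} and dividing by $t^2/d$, we find
\[
c\,d^{-\gamma}\le C\big(t/d+(t/d)^{1/8}+d\,t^{-1-\theta}\big)\le Cd^{-\theta/24}.
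\]
Since $\gamma<\theta/24$, this is impossible for large $d$. Proposition \ref{prop:flat} is proved. \qed

\section{The correlation kernel as an expectation}\label{sec:obs}

\subsection{Formulation of the result}

Fix $s\in\N^\circ$ and $\rho$, and consider only dipoles of size at most $\rho$. The flatness thresholds of this section, denoted by $\delta$ and $\eps$ with subscripts, depend only on $\Gamma$ and $s$. Other constants may also depend on $\rho$, unless we say otherwise. We write $K=K_G$ and $A=A_G$.

\begin{proposition}\label{prop:obs}
There are $\delta_*>0$ and $k_0$, and for every dipole $\dd=(b,w)$ and $k\ge k_0$ a real function $O_k^\dd$ of the boundary state on $D_{2^k}(b)$, with the following property. Let $G$ be $(s,\delta_*)$-flat on $D_R$, where $R\ge C$. Let $O^\dd$ be the sum of the $O_k^\dd$ with $2^k\le R/8$. Then for all dipoles $\dd=(b,w)$ and $\dd'=(b',w')$ with $b,b'\in D_{R/4}$,
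\begin{gather}
|A(b,w)|\le C,\qquad\E(O_k^\dd)^2\le Ce^{-c2^k}\quad(2^k\le R/8),\label{obs1}\\
|\E O^\dd-A(b,w)|\le Ce^{-cR},\label{obs2}\\
\big|\Cov(O^\dd,O^{\dd'})+A(b,w')A(b',w)\big|\le Ce^{-c|b-b'|}.\label{obs3}
\end{gather}
\end{proposition}

\subsection{Filling in a dipole}

\begin{lemma}\label{lem:repair}
There are $\eps_0>0$ and $C_0$, independent of $\rho$, such that the following holds for $\eps\le\eps_0$ and $r$ large depending on $\eps,\rho$. Let $G$ coincide with $\Gamma$ on $D_{2r}(b)$. Let $M^\circ$ be a matching of $G$ which covers all vertices of this disc except those of $\dd=(b,w)$. Suppose that $h^\circ$ is $(s,\eps)$-flat on $D_r(b)$. Then $M^\circ$ can be changed inside $D_{r/2}(b)$ so that it covers $\dd$ as well, and its new height function is $(s,C_0\eps)$-flat on $D_r(b)$.
\end{lemma}

\begin{proof}
On the faces in $D_r(b)$, the function $h^\circ$ is within $m:=\eps r$ of an affine function $\la$ of slope $s$. Apply Lemma \ref{lem:glue} with $h_1=\hat\la$, $h_2=h^\circ$ and $\tau(y)=|y-b|-r/4$. If $\eps_0$ is small, the result equals $\hat\la$ on $D_{r/8}(b)$ and $h^\circ$ outside $D_{3r/8}(b)$. The path of the dipole lies well inside $D_{r/8}(b)$, so \eqref{constraint} holds at every edge.
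\end{proof}

\begin{lemma}\label{lem:ratio}
Let $\delta_1:=\delta(s,\eps_0)$ be as in Proposition \ref{prop:flat}. There is $C_1$ such that, if $G$ is $(s,\delta_1)$-flat on $D_R$, $R\ge C_1$ and $b,b'\in D_{R/4}$, then
\[
Z(G\setminus\dd)\le C_1Z(G),\qquad Z(G\setminus(\dd\cup\dd'))\le C_1Z(G),
\]
where in the second inequality we assume that $|b-b'|\ge C_1$.
\end{lemma}

\begin{proof}
Let $G^\circ$ be either graph; we may assume that $Z(G^\circ)>0$. Fix a large constant $r$. By Proposition \ref{prop:flat}, with $\Pp_{G^\circ}$-probability at least $1/2$ the function $h^\circ$ is $(s,\eps_0)$-flat on the disc of radius $r$ around each dipole. Lemma \ref{lem:repair} maps every such matching to a perfect matching of $G$, changing only edges in these discs. This map changes weights by a bounded factor, and its fibers have bounded size.
\end{proof}

\subsection{Good boundary states}

Call a boundary state $\xi$ on $D_{2^k}(b)$ \emph{good} for the dipole $\dd=(b,w)$ if
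\[
Z(\Gamma_\xi)>0\qquad\text{and}\qquad Z(\Gamma_\xi\setminus\dd)\le C_1Z(\Gamma_\xi).
\]
Fix a large $k_0$. For a matching $M^\circ$ which misses $\dd$, let $\kk_\dd(M^\circ)$ be the least $k\ge k_0$ for which its boundary state on $D_{2^k}(b)$ is good, or $\infty$ if there is none. Put
\[
\eps_1:=\min\big(\eps_0,\delta_1/(4C_0)\big),\qquad\delta_*:=\min\big(\delta_1,\delta(s,\eps_1)\big).
\]

\begin{lemma}\label{lem:tail}
In the setting of Proposition \ref{prop:obs}, let $j\ge k_0$ and $2^j\le R/8$. Let $G^\circ$ be either $G\setminus\dd$, or $G\setminus(\dd\cup\dd')$ with $|b-b'|\ge4\cdot2^j$. Then the perfect matchings of $G^\circ$ with $\kk_\dd>j$ have total weight at most $Ce^{-c2^j}Z(G)$.
\end{lemma}

\begin{proof}
Let $r=2^j$. By Proposition \ref{prop:flat} and Lemma \ref{lem:ratio}, it suffices to show that the boundary state $\xi$ on $D_r(b)$ is good whenever $h^\circ$ is $(s,\eps_1)$-flat on this disc.

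In that case Lemma \ref{lem:repair} gives a matching with the same $\xi$ which covers $\dd$ and is $(s,\delta_1/4)$-flat. So $Z(\Gamma_\xi)>0$. By Corollary \ref{cor:boundary}, the graph $\Gamma_\xi$ is $(s,\delta_1)$-flat on $D_{r-C}(b)$. Lemma \ref{lem:ratio}, applied now to $\Gamma_\xi$, shows that $\xi$ is good.
\end{proof}

\subsection{Completing the proof}

A perfect matching $M$ is a bijection from white to black vertices. If some dipoles have been deleted, extend the bijection by $w\mapsto b$ for each of them. Let $K(M)$ be the sign of this bijection times $\prod_{e\in M}K(e)$. Then $\Pp_G(M)=K(M)/\det K$. Cramer's rule and Jacobi's identity for minors of the inverse read
\begin{align}
A(b,w)&=\frac1{\det K}\sum_{M^\circ\text{ of }G\setminus\dd}K(M^\circ),\label{Cramer}\\
A(b,w)A(b',w')-A(b,w')A(b',w)&=\frac1{\det K}\sum_{M^\circ\text{ of }G\setminus(\dd\cup\dd')}K(M^\circ),\label{Jacobi}
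\end{align}
for disjoint $\dd,\dd'$. In particular, $|A(b,w)|\le C_1$ by Lemma \ref{lem:ratio}.

Let $\xi$ be the boundary state of a perfect matching on $D_{2^k}(b)$. If $\xi$ is not good, set $O_k^\dd(\xi):=0$. Otherwise set
\[
O_k^\dd(\xi):=\Big(\sum_{M^\circ\text{ of }\Gamma_\xi\setminus\dd,\ \kk_\dd(M^\circ\cup\xi)=k}K(M^\circ)\Big)\Big/\Big(\sum_{M\text{ of }\Gamma_\xi}K(M)\Big),
\]
where both signs refer to one ordering of the vertices of $\Gamma_\xi$. This formula does not involve $G$. The denominator is $\pm Z(\Gamma_\xi)$, so $|O_k^\dd|\le C_1$.

To compute $\E O_k^\dd$, fix the edges which do not have both ends in the disc. The signed weight of a matching factors into the signed weight of its inner part and a factor determined by the fixed edges. That factor is the same with or without the dipole. Summing over the inner part cancels the denominator of $O_k^\dd$. Also, every outer part with a good boundary state occurs in a perfect matching of $G$. Thus
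\begin{equation}\label{EOk}
\E O_k^\dd=\frac1{\det K}\sum_{M^\circ\text{ of }G\setminus\dd,\ \kk_\dd=k}K(M^\circ).
\end{equation}
The same computation with absolute values, together with Lemma \ref{lem:tail}, gives $\E|O_k^\dd|\le Ce^{-c2^k}$. Since $O_k^\dd$ is bounded, \eqref{obs1} follows.

Write $O^\dd_{\le j}:=\sum_{k\le j}O_k^\dd$. From \eqref{Cramer}, \eqref{EOk} and Lemma \ref{lem:tail},
\begin{equation}\label{truncated}
|\E O^\dd_{\le j}-A(b,w)|\le Ce^{-c2^j},\qquad 2^j\le R/8 .
\end{equation}
This contains \eqref{obs2}.

It remains to prove \eqref{obs3}. If $|b-b'|<4\cdot2^{k_0}$, both terms are bounded. For the covariance this follows from \eqref{obs1}. For the product it follows from Lemma \ref{lem:ratio} with a larger $\rho$, since $\delta_1$ does not depend on $\rho$.

Otherwise take the largest $j$ with $4\cdot2^j\le|b-b'|$. For $k,k'\le j$ the discs $D_{2^k}(b)$ and $D_{2^{k'}}(b')$ are far apart, so the computation above can be made in both of them at once. It shows that $\E(O^\dd_{\le j}O^{\dd'}_{\le j})$ is the right-hand side of \eqref{Jacobi}, restricted to the matchings with $\kk_\dd\le j$ and $\kk_{\dd'}\le j$. By Lemma \ref{lem:tail}, dropping this restriction costs at most $Ce^{-c2^j}$. Together with \eqref{truncated}, this gives \eqref{obs3} for the truncated sums. By \eqref{obs1}, they differ from $O^\dd$ and $O^{\dd'}$ by at most $Ce^{-c2^j}$ in $L^2$. Proposition \ref{prop:obs} is proved. \qed

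\section{Ward identity and asymptotics in the bulk}\label{sec:Ward}

\subsection{The identity}

Fix $a\in\Z^2\setminus\{0\}$. Let $G$ coincide with $\Gamma$ on $D_R$, with $R$ large, and let $f$ be a real function on $\R^2$ supported in $D_{R/8}$. Define operators $X$ and $Y$, on functions of black and of white vertices respectively, by their action on indicator functions:
\[
X1_b:=f(b)1_{b+a},\qquad Y1_w:=f(w)1_{w+a}.
\]
Put $J:=KX-YK$. Since $K$ is periodic in $D_R$, the only nonzero entries of $J$ are among
\begin{equation}\label{J}
J(w+a,b)=K(w,b)\big(f(b)-f(w)\big),\qquad wb\text{ an edge}.
\end{equation}

\begin{lemma}\label{lem:Ward}
We have $AJA=XA-AY$, and
\[
\tr(AJAJ)=\sum_{wb}K(w,b)\,A(b,w+2a)\,\Delta(w,b),
\]
where the sum is over the edges in $D_{R/4}$ and
\[
\Delta(w,b):=\big(f(b)-f(w+a)\big)^2-\tfrac12\big(f(b)-f(b+a)\big)^2-\tfrac12\big(f(w)-f(w+a)\big)^2 .
\]
\end{lemma}

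\begin{proof}
The first identity follows from $A=K^{-1}$. Next, $AJ=X-AYK$, so
\[
\tr(AJAJ)=\tr X^2-2\tr(AYKX)+\tr Y^2=\tr\big(A(KX^2-2YKX+Y^2K)\big).
\]
Let $g(x):=\frac12(f(x+a)^2-f(x)^2)$, and define $X'1_b:=g(b)1_{b+2a}$ and $Y'1_w:=g(w)1_{w+2a}$. These operators have zero diagonals. Therefore
\[
\tr\big(A(KX'-Y'K)\big)=\tr X'-\tr Y'=0 .
\]
The matrix $KX^2-2YKX+Y^2K-KX'+Y'K$ can have nonzero entries only at the positions $(w+2a,b)$ with $wb$ an edge. Such an entry is $K(w,b)$ times
\[
f(b)f(b+a)-2f(b)f(w+a)+f(w)f(w+a)-g(b)+g(w).
\]
Expanding the squares shows that this expression is $\Delta(w,b)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kernel}(i)}

Take $\delta=\delta_*$. Apply Proposition \ref{prop:obs} with a bound on the size of dipoles which covers all the pairs of vertices used below. The first inequality of the theorem is in \eqref{obs1}.

For the second one let $a\ne0$. Take $f=1$ on $D_{\sqrt R}$, $f=0$ outside $D_{R/8}$, and $f$ affine in $\log|x|$ in between. For points $x,x'$ at bounded distance,
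\[
|f(x)-f(x')|\le\frac C{(1+|x|)\log R}.
\]
The squares of these bounds, summed over the vertices in $D_R$, give $O(1/\log R)$. So \eqref{J}, Lemma \ref{lem:Ward} and \eqref{obs1} imply
\[
\sum_{w',b'}J(w',b')^2\le\frac C{\log R},\qquad|\tr(AJAJ)|\le\frac C{\log R}.
\]

Consider the random variable $\mathcal J:=\sum_{w',b'}J(w',b')\,O^{(b',w')}$. The errors in \eqref{obs3} are summable, so
\[
\Var\mathcal J\le-\tr(AJAJ)+C\sum_{w',b'}J(w',b')^2\le\frac C{\log R}.
\]
Now let $b,w\in D_\rho$ and $\dd:=(b+a,w)$. All the dipoles occurring in $\mathcal J$ are at distance at least $\sqrt R-C$ from $\dd$. By \eqref{obs3}, Lemma \ref{lem:Ward}, and $f(b)=f(w)=1$,
\begin{align*}
\Cov(O^\dd,\mathcal J)&=-(AJA)(b+a,w)+O(e^{-c\sqrt R})\\
&=A(b+a,w+a)-A(b,w)+O(e^{-c\sqrt R}).
\end{align*}
Since $\Var O^\dd\le C$, the Cauchy--Schwarz inequality bounds this covariance by $C/\sqrt{\log R}$. \qed

\subsection{Proof of Theorems \ref{thm:bulk} and \ref{thm:Liouville}}

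Let $\mu$ be a subsequential local limit of the measures $\Pp_{G_n}$. It is a Gibbs measure on the perfect matchings of $\Gamma$. By \eqref{det} and Theorem \ref{thm:kernel}(i), it is $\Z^2$-invariant.

Since $\delta_n\to0$, the bound \eqref{locallaw} passes to $\mu$ for every $\eps>0$ and every $r$. By the Borel--Cantelli lemma, $h(x)=s\cdot x+o(|x|)$ almost surely. So almost every ergodic component of $\mu$ has slope $s$. The ergodic components of an invariant Gibbs measure are Gibbs \cite[Chapter 14]{Georgii}, and Theorem \ref{thm:Sheffield} gives $\mu=\mu_s$. By compactness, this proves Theorem \ref{thm:bulk}.

Now let $\mu$ be as in Theorem \ref{thm:Liouville}. Given the boundary state $\xi$ on $D_R$, the matching inside has law $\Pp_{\Gamma_\xi}$. Let $\delta_R\to0$ slowly enough. By Corollary \ref{cor:boundary}, with probability tending to $1$ the graph $\Gamma_\xi$ is $(s,\delta_R)$-flat on $D_{R-C}$. Theorem \ref{thm:bulk} holds along every sequence of such graphs, and hence uniformly in them. Averaging over $\xi$ and letting $R\to\infty$, we get $\mu=\mu_s$. \qed

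\subsection{Proof of Theorem \ref{thm:kernel}(ii) and (iii)}

Each $O_k^\dd$ depends on finitely many edges and does not depend on $G_n$. So Theorem \ref{thm:bulk}, \eqref{obs1} and \eqref{obs2} give
\[
A_{G_n}(b,w)\to A_s(b,w):=\sum_{k\ge k_0}\int O_k^{(b,w)}\,d\mu_s .
\]
This proves (ii). Passing to the limit in \eqref{det} shows that $A_s$ is a correlation kernel for $\mu_s$.

We next check that $A_s(b,w)$ is continuous in $s$. Let $s_j\to s$ in $\N^\circ$. By Lemma \ref{lem:discretize} and Corollary \ref{cor:boundary}, there are arbitrarily flat graphs of slope $s_j$ on arbitrarily large discs. Using (ii), choose $G_j$ which is $(s_j,1/j)$-flat on $D_{R_j}$, with $R_j\ge j$ and $|A_{G_j}(b,w)-A_{s_j}(b,w)|\le1/j$. The sequence $G_j$ satisfies the assumptions of Theorem \ref{thm:bulk} with slope $s$. Hence $A_{s_j}(b,w)\to A_s(b,w)$.

Finally, consider lozenge tilings, and let $A'_s(b,w)$ be the right-hand side of \eqref{beta}. It is known that \eqref{det} holds for $\mu_s$ with the kernel $A_s'$; see \cite{OR}, \cite[\S4]{KOS}, \cite{GorinBook}. In particular, $A_s(b,w)=A'_s(b,w)$ when $wb$ is an edge.

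We prove the equality in general, for all $s$ at once, by induction on the graph distance. Take a shortest path $w,b',\dots,w',b$ with at least three edges. Compute the probability that both $wb'$ and $w'b$ are matched, using each of the two kernels. With the induction hypothesis, this gives
\[
\big(A_s(b,w)-A'_s(b,w)\big)\,A'_s(b',w')=0 .
\]
The second factor is a nonconstant harmonic function of $\Omega$, so it is nonzero for a dense set of slopes. The first factor is continuous in $s$, and therefore vanishes identically. \qed

\end{document}
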